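\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}

\newcommand{\ba}{{\bf a}}
\newcommand{\bd}{{\bf d}}
\newcommand{\be}{{\bf e}}
\newcommand{\bff}{{\bf f}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bu}{{\bf u}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\dimv}{{\bf dim}\,}
\newcommand{\Htaut}{H_{\rm taut}}

\begin{document}

\parindent0pt
\parskip1.5ex
\title{Every very general quiver Grassmannian satisfies the generalized Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subrepresentations of dimension vector $\be$ of a complex representation $M$ of a finite quiver $Q$ form a projective variety $\Gr_\be(M)$. Reineke \cite{Reineke} showed that all projective varieties arise in this way. In this note we show that the generalized Hodge and Bloch conjectures can nevertheless be proved when $M$ is a general representation in the sense of \cite{Schofield}, with no condition on $Q$ or on the dimension vectors.

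Here \emph{general} refers to a dense Zariski open set of representations of a given dimension vector; for these, $\Gr_\be(M)$ is smooth. \emph{Very general} means outside countably many analytic subvarieties of lower dimension. Cohomology and Chow groups have rational coefficients. We write $F^c$ for the Hodge filtration, and $N^cH^k(X)$ for the space of classes vanishing outside some Zariski closed subset of codimension at least $c$.

\begin{theorem}\label{main}
Let $X=\Gr_\be(M)$, for any finite quiver and any dimension vectors.
\begin{description}
\item[(i)] If $M$ is very general, then $N^cH^k(X)=H^k(X)\cap F^c$ for all $k$ and $c$. In particular, $X$ satisfies the Hodge conjecture and Grothendieck's generalized Hodge conjecture.
\item[(ii)] If $M$ is general, then $X$ satisfies the generalized Bloch conjecture, in the following two forms. If $H^{p,0}(X)=0$ for all $p>n$, then $\CH_0(X)$ is supported on a closed subset of dimension at most $n$. If $H^{p,q}(X)=0$ whenever $p\neq q$ and $q\leq i$, then the cycle class map is injective on $\CH_i(X)$.
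\end{description}
\end{theorem}

The equality in (i) is Hodge's original formulation. It fails for some smooth projective varieties \cite{Grothendieck}, hence for some special $M$. For rigid $M$, the vanishing of odd cohomology is due to Nakajima \cite{Nakajima} and Qin \cite{Qin}, and Cerulli Irelli, Esposito, Franzen and Reineke \cite{CEFR} proved that the cycle class map is bijective. For general $M$ these statements are false \cite[Example 3.6]{DWZ}. The varieties in Theorem \ref{main} include resolutions of the rank loci of general matrices of linear forms, and of intersections of general Schubert varieties in a Grassmannian.

We deduce Theorem \ref{main} from a description of the whole cohomology, Theorem \ref{structure} below. The Fourier transform and the stratification used for it are taken from \cite{Nakajima}, and our multiplicity formula is a variant of the analysis given there. Lifting a cohomological identity to Chow groups on the fibre square of a family is an idea of Voisin \cite{Voisin}. The new point is that every irreducible piece of the cohomology reappears in a suitably chosen quiver Grassmannian, where it contains a holomorphic form of top degree.\\

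We may assume that $Q$ is bipartite, that is, $Q_0=Q_0^-\sqcup Q_0^+$ and all arrows go from $Q_0^-$ to $Q_0^+$. Indeed, replace each vertex $i$ by an arrow $g_i:i^-\to i^+$ and each arrow $i\to j$ by an arrow $i^-\to j^+$, and repeat the entries of the dimension vectors. The new representations with all $g_i$ invertible form the product of a general linear group with the old representation space, and the quiver Grassmannians are unchanged.

So let $Q$ be bipartite. Fix a $Q_0$-graded vector space $V$ of dimension vector $\bd$, and put $R=\bigoplus_{\alpha:i\to j}\Hom(V_i,V_j)$ and $G=\prod_i{\rm GL}(V_i)$. For representations $A$ and $B$, the spaces $\Hom(A,B)$ and $\Ext^1(A,B)$ are the kernel and the cokernel of
$$\delta_{A,B}:\bigoplus_{i\in Q_0}\Hom(A_i,B_i)\to\bigoplus_{\alpha:i\to j}\Hom(A_i,B_j),\qquad x\mapsto(B_\alpha x_i-x_jA_\alpha)_\alpha.$$
The difference of their dimensions is the Euler form $\langle\dimv A,\dimv B\rangle$. Let $\Gr_\be(V)=\prod_i\Gr_{e_i}(V_i)$, and let $Z_\be\subset R\times\Gr_\be(V)$ consist of the pairs $(M,U)$ such that $U$ is a subrepresentation of $M$. This is a vector bundle over $\Gr_\be(V)$, of dimension $\dim R+\langle\be,\bd-\be\rangle$, and the projection $\pi_\be:Z_\be\to R$ has fibres $\Gr_\be(M)$. Let $R^\circ\subset R$ be a dense open set over which all $\pi_\be$ are smooth. We write $\Htaut^*(\Gr_\be(M))$ for the subring generated by the Chern classes of the tautological bundles, that is, for the image of $H^*(\Gr_\be(V))$.

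For a dimension vector $\ba$, let $\bar a_i$ be the sum, over all arrows incident to $i$, of the entry of $\ba$ at the other end. Call $\ba$ \emph{admissible} if $a_i\leq d_i$ and $a_i\leq\bar a_i$ for all $i\in Q_0$. To an admissible $\ba$ we attach dimension vectors $\bn$ and $\bu$ by
$$n_i=\max(0,d_i-\bar a_i),\qquad u_i=\left\{\begin{array}{ll}a_i&\mbox{for }i\in Q_0^-,\\ d_i-a_i-n_i&\mbox{for }i\in Q_0^+.\end{array}\right.$$
Let $N$ be a general representation of dimension vector $\bn$. The subrepresentations $N'\subset N$ on which $\langle\bu,\dimv N'\rangle$ is maximal are closed under intersection, since this function is additive. Let $T$ be the smallest one, and $\bt=\dimv T$. We put
$$\bff=\bu+\bt,\qquad X_\ba=\Gr_\bff(M),\qquad m_\ba=\langle\bff,\bd-\bff\rangle,\qquad Y_{\ba,\be}=\Gr_{\be-\bu}(N).$$
For $M\in R^\circ$, the variety $X_\ba$ is empty or of pure dimension $m_\ba$.

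\begin{theorem}\label{structure}
Let $Q$ be bipartite and $M\in R^\circ$. For every admissible $\ba$ with $X_\ba\neq\emptyset$ there is a Hodge substructure $L_\ba\subset H^{m_\ba}(X_\ba)$ with the following properties.
\begin{description}
\item[(i)] The $L_\ba$ are absolutely irreducible, pairwise non-isomorphic representations of $\pi_1(R^\circ,M)$, and $L_\ba^{m_\ba,0}\neq0$.
\item[(ii)] For non-empty $X=\Gr_\be(M)$ there are isomorphisms of representations
$$H^k(X)\simeq\bigoplus_\ba L_\ba\otimes\Htaut^{\,k-\dim X+\dim Y_{\ba,\be}}(Y_{\ba,\be}),$$
the sum running over those $\ba$ for which $X_\ba$ and $Y_{\ba,\be}$ are non-empty.
\item[(iii)] Every non-zero equivariant map $L_\ba\to H^k(X)$ is induced by an algebraic cycle on $X_\ba\times X$ of dimension $\dim X-r$, where $2r=k-m_\ba$.
\end{description}
\end{theorem}

The term $\ba=0$ in (ii) is $\Htaut^k(X)$. As an illustration, take two vertices joined by $s$ arrows, $\bd=(l,s)$ with $l\geq s$, and $\be=(1,s-1)$. Then $X$ resolves a determinantal hypersurface of degree $s$ in ${\bf P}^{l-1}$. The only other possible term is $\ba=(1,1)$, with $\bff=(l-s+1,s-1)$ and $m_\ba=2s-l-2$. For $(l,s)=(4,3)$, the points of $X_\ba$ are six lines on a cubic surface.\\

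To prove Theorem \ref{structure}, we first decompose ${\rm R}\pi_{\be*}\Q$. Using the trace, we view a point $\varphi$ of the dual space $R^*$ as a tuple of maps $\varphi_\alpha:V_j\to V_i$, one for each arrow $\alpha:i\to j$. For $i\in Q_0^-$, let $I_i\subset V_i$ be the sum of the images of the $\varphi_\alpha$. For $j\in Q_0^+$, let $K_j\subset V_j$ be the intersection of their kernels. The annihilator of the subbundle $Z_\be$ is
$$Z'_\be=\{(\varphi,U)\in R^*\times\Gr_\be(V)\,:\,I_i\subset U_i\mbox{ for }i\in Q_0^-,\ U_j\subset K_j\mbox{ for }j\in Q_0^+\}.$$
Let $\pi'_\be$ be its projection to $R^*$. We use the following properties of the Fourier transform, see \cite{Brylinski} and \cite[Sections 3.7, 5.5, 10.3]{KS}. It is an equivalence between the derived categories of monodromic constructible complexes on $R$ and on $R^*$. It preserves perverse sheaves, and it preserves singular supports, viewed as subsets of $R\times R^*$. It takes ${\rm R}\pi_{\be*}\Q[\dim Z_\be]$ to ${\rm R}\pi'_{\be*}\Q[\dim Z'_\be]$.

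Let $S_\ba\subset R^*$ be the locus where $\dim I_i=a_i$ and $\dim V_j/K_j=a_j$ for all $i\in Q_0^-$ and $j\in Q_0^+$. It is open in the vector bundle with fibres $\bigoplus_\alpha\Hom(V_j/K_j,I_i)$ over the variety of choices of the $I_i$ and $K_j$. So it is smooth and irreducible, and it is non-empty exactly for admissible $\ba$. On $S_\ba$ the $I_i$ and $K_j$ form vector bundles, and the scheme-theoretic preimage $\widetilde S_\ba$ of $S_\ba$ in $Z'_\be$ is the corresponding bundle of products of Grassmannians. Thus the cohomology sheaves of ${\rm R}\pi'_{\be*}\Q$, and of its direct summands, are constant on each $S_\ba$. By the decomposition theorem \cite{BBD}, the complex ${\rm R}\pi'_{\be*}\Q$ is therefore a sum of shifts of the complexes $\IC(\overline{S_\ba})$ with trivial coefficients. Let $P_\ba$ be the perverse sheaf on $R$ whose Fourier transform is $\IC(\overline{S_\ba})$. The $P_\ba$ are absolutely simple and pairwise non-isomorphic, $P_0$ is the constant perverse sheaf, and
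\begin{equation}\label{dec}
{\rm R}\pi_{\be*}\Q[\dim Z_\be]\simeq\bigoplus_\ba P_\ba\otimes B_{\ba,\be}
\end{equation}
for graded vector spaces $B_{\ba,\be}$. By Verdier duality on $R^*$, these are symmetric about degree $0$.\\

Next we describe the conormal vectors of $S_\ba$. The tangent space at $\varphi$ is the sum of $\bigoplus_\alpha\Hom(V_j/K_j,I_i)$ and the tangent space of the $G$-orbit. So $W\in R$ is conormal to $S_\ba$ at $\varphi$ if and only if $W_\alpha(I_i)\subset K_j$ for all $\alpha:i\to j$, and
\begin{equation}\label{moment}
\sum_{\alpha:i\to\bullet}\varph_\alpha W_\alpha=0\ \mbox{ for }i\in Q_0^-,\qquad\sum_{\alpha:\bullet\to j}W_\alpha\varphi_\alpha=0\ \mbox{ for }j\in Q_0^+.
\end{equation}
Choose complements $V_i=I_i\oplus V_i'$ and $V_j=K_j\oplus V_j'$. Let $D_i$ be the kernel of the surjection $\bigoplus_{\alpha:i\to j}V_j'\to I_i$ given by $\varphi$, and let $D_j$ be the cokernel of the injection $V_j'\to\bigoplus_{\alpha:i\to j}I_i$. Their dimensions are $\bar a_i-a_i$ and $\bar a_j-a_j$. In terms of the blocks of $W$, a conormal vector is then the same as an arbitrary family of linear maps
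$$y_i:V_i'\to D_i,\qquad z_j:D_j\to K_j,\qquad w_\alpha:V_i'\to K_j.$$
Fix a general point $\xi=(W,\varphi)$ of the conormal bundle, and define subrepresentations $U^0\subset U^1$ of $W$ by
$$U^0_i=I_i,\quad U^0_j={\rm im}\,z_j,\qquad\quad U^1_i=I_i\oplus\ker y_i,\quad U^1_j=K_j.$$
As the $y_i$ and $z_j$ have maximal rank, $U^0$ and $N=U^1/U^0$ have dimension vectors $\bu$ and $\bn$. By construction, we have an equality of schemes
\begin{equation}\label{fibre}
\{U\in\Gr_\be(W)\,:\,(\varphi,U)\in Z'_\be\}=\{U\in\Gr_\be(W)\,:\,U^0\subset U\subset U^1\}=\Gr_{\be-\bu}(N).
\end{equation}
Moreover, $(U^0,N)$ is a general pair of representations. Indeed, $U^0$ is determined by the kernels of the surjections $\bigoplus_{\alpha:i\to j}I_i\to U^0_j$. Each of them is a general subspace containing the general subspace $\varphi(V_j')$, so $U^0$ is general. The maps of $N$ are induced by the $w_\alpha$, which are independent of $\varphi$, the $y_i$ and the $z_j$. In particular, (\ref{fibre}) is the variety $Y=Y_{\ba,\be}$.

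We claim that
\begin{equation}\label{mult}
B_{\ba,\be}^{\,p}\simeq\Htaut^{\,p+\dim Y}(Y),
\end{equation}
where the right hand side is zero if $Y$ is empty. We compute on $R^*$ by means of intersection forms, as in \cite{dCM}. Let $\iota$ be the inclusion of $S_\ba$, and consider the natural map $\iota^!\to\iota^*$ on cohomology stalks at the general point $\varphi$. It is bijective for $\IC(\overline{S_\ba})$. It is zero for any other $\IC(\overline{S_{\ba'}})$, since the source lives in degrees greater than $-\dim S_\ba$ and the target in degrees less than $-\dim S_\ba$. So, up to a shift, $B_{\ba,\be}$ is the image of this map for ${\rm R}\pi'_{\be*}\Q$. By base change and the Thom isomorphism, the latter is multiplication by the Euler class of ${\cal N}$ on $H^*(\Phi)$. Here $\Phi$ is the fibre of $\pi'_\be$ over $\varphi$, and ${\cal N}$ is the restriction to $\Phi$ of the normal bundle of $\widetilde S_\ba$ in $Z'_\be$.

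Since $\widetilde S_\ba$ is the scheme-theoretic preimage of $S_\ba$, the bundle ${\cal N}^*$ is generated by the sections coming from the conormal vectors of $S_\ba$ at $\varphi$. The section given by $W$ is the differential of the function $W\circ\pi'_\be$ on $Z'_\be$. By (\ref{moment}), this differential vanishes along $G$-orbits at the points of $\Phi$. It vanishes along the fibre of $Z'_\be$ over $U$ exactly when $(W,U)\in Z_\be$. So the zero set of the section is $Y$, and by Bertini's theorem the Euler class of ${\cal N}$ is $\pm[Y]$. Hence $B_{\ba,\be}$ is a shift of $H^*(\Phi)/{\rm Ann}[Y]$. If $Y\neq\emptyset$, the extreme degrees of this space are $0$ and $2\dim Y$, so the symmetry of $B_{\ba,\be}$ shows that the shift is by $\dim Y$.

The space $H^*(\Phi)/{\rm Ann}[Y]$ does not change if $\Phi$ is replaced by its subvariety $\prod_i\Gr_{e_i-u_i}(N_i)$, because the inclusion is surjective on cohomology and injective on homology. It is therefore a quotient of $\Htaut^*(Y)$. On the other hand, apply what we have proved to the dimension vectors $\bn$ and $\be-\bu$ and to the stratum $S_0$. This shows that the dimension of $H^*(\Phi)/{\rm Ann}[Y]$ is the dimension of the monodromy invariant part of $H^*(Y)$, which contains $\Htaut^*(Y)$. This proves (\ref{mult}).\\

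We now turn to the dimension vector $\bff$ and construct a holomorphic form. Let $T\subset N$ be as above, let $U\subset U^1$ be its preimage, and put $E=W/U^1$. We claim that
\begin{equation}\label{van}
\Hom(U,N/T)=0\qquad\mbox{and}\qquad\Hom(T,W/U)=0.
\end{equation}
By the choice of $T$, the form $\langle\bu,-\rangle$ is positive on non-zero quotients of $T$ and non-positive on subrepresentations of $N/T$. Therefore $\Hom(T,N/T)=0$.

Schofield's formula \cite[Theorem 5.4]{Schofield} says that $\dim\Hom(U^0,N)$, for a general pair $(U^0,N)$, is the maximum of $\langle\bu,\dimv N'\rangle$ over the subrepresentations $N'$ of $N$. Thus
$$\langle\bu,\bt\rangle\leq\dim\Hom(U^0,T)\leq\dim\Hom(U^0,N)=\langle\bu,\bt\rangle.$$
It follows that $\Ext^1(U^0,T)=0$ and $\Hom(U^0,T)=\Hom(U^0,N)$, and then the long exact sequence gives $\Hom(U^0,N/T)=0$.

Finally, let $g:T\to E$ be a morphism. The $\varphi_\alpha$ induce maps $E_j\to U^0_i$, so the tuple $(\varphi_\alpha g_j)$ is a linear form on the target of $\delta_{U^0,T}$. By (\ref{moment}) it vanishes on the image of $\delta_{U^0,T}$, so it is zero since $\Ext^1(U^0,T)=0$. By the definition of $K_j$, this gives $g_j=0$ for $j\in Q_0^+$. The maps $E_i\to\bigoplus_{\alpha:i\to j}E_j$ are injective, so also $g_i=0$ for $i\in Q_0^-$. Hence $\Hom(T,E)=0$. Since $U$ is filtered by $U^0$ and $T$, and $W/U$ by $N/T$ and $E$, we obtain (\ref{van}).

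Any subrepresentation of $N$ of dimension vector $\bt$ maximizes $\langle\bu,-\rangle$, so it contains $T$ and equals $T$. As the tangent space $\Hom(T,N/T)$ vanishes, the scheme $Y_{\ba,\bff}$ is a single reduced point. By (\ref{mult}), $P_\ba$ occurs exactly once in (\ref{dec}) for $\be=\bff$, and it occurs in degree $0$.

We claim that \emph{the canonical bundle $\omega$ of $Z_\bff$ has a global section $\sigma$ which does not vanish at the point $(W,U)$.} Let ${\cal A}_i$ and ${\cal B}_i$ be the tautological sub- and quotient bundles on $Z_\bff$. For a linear form $\theta$ on ${\bf Z}^{Q_0}$ with coefficients $\theta_i\in{\bf Z}$, put ${\cal L}(\theta)=\bigotimes_i(\det{\cal A}_i)^{\theta_i}$. The variety $Z_\bff$ is the transversal zero locus of a section of $\bigoplus_{\alpha:i\to j}{\cal H}om({\cal A}_i,{\cal B}_j)$ on $R\times\Gr_\bff(V)$. The adjunction formula therefore gives
$$\omega\simeq{\cal L}(\langle-,\bd-\bff\rangle+\langle\bff,-\rangle)={\cal L}(\langle-,\bn-\bt\rangle)\otimes{\cal L}(\langle\bt,-\rangle)\otimes{\cal L}(\theta),$$
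where $\theta=\langle-,\dimv E\rangle+\langle\bu,-\rangle$. We find a suitable section of each factor.

At vertices of either kind we have $\theta_i=d_i-n_i-\bar a_i\leq0$, so ${\cal L}(\theta)$ is globally generated. For the other two factors we use determinants, as in \cite{SchofieldSI}. Consider the bundle maps $\delta_{{\cal A},N/T}$ and $\delta_{T,{\cal B}}$, in which $N/T$ and $T$ are held constant. Each is a map ${\cal E}_0\to{\cal E}_1$ with ${\cal E}_1$ globally generated, and it is injective at $(W,U)$ by (\ref{van}). Choose global sections of ${\cal E}_1$ which give a basis of the cokernel at this point. Taking the determinant yields a section of $\det{\cal E}_0^{-1}\otimes\det{\cal E}_1$ which is non-zero at $(W,U)$. This line bundle is ${\cal L}(\langle-,\bn-\bt\rangle)$ in the first case and ${\cal L}(\langle\bt,-\rangle)$ in the second. The product of the three sections is the desired $\sigma$.\\

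We show that $\sigma$ has a non-zero component in $P_\ba$. For this we use Saito's theory \cite{Saito1,Saito2}, applied to the projective morphism $\pi=\pi_\bff$ from $Z=Z_\bff$ to $R$. The filtered direct image of the right $D$-module $\omega$ is strict. Its zeroth cohomology ${\cal H}$ underlies a polarizable Hodge module, whose perverse sheaf is the degree $0$ part of (\ref{dec}), and whose lowest filtration step is $\pi_*\omega$. Such a Hodge module is a direct sum of modules with strict support, each of which is the extension of a polarizable variation of Hodge structure. The isotypic components of such a variation are subvariations \cite[Proposition 1.13]{Deligne}. So there is a decomposition of Hodge modules
$${\cal H}={\cal H}'\oplus{\cal H}''$$
in which ${\cal H}'$ has perverse sheaf $P_\ba$.

Let $p:Z\times R^*\to R\times R^*=T^*R$ be the projection. Pulling back covectors along $\pi$ defines a section of $\Omega^1_Z$ on $Z\times R^*$; let $C$ be its zero scheme. By strictness, $\gr\,{\cal H}$ is the zeroth direct image under $p$ of the Koszul complex
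$$\cdots\to\Omega_Z^{\dim Z-1}\otimes{\cal O}_{Z\times R^*}\to\omega\otimes{\cal O}_{Z\times R^*}$$
of this section, with the last term in degree $0$ (see \cite{Laumon}). The cohomology sheaves of this complex are ${\cal O}_C$-modules, and the one in degree $0$ is $\omega\otimes{\cal O}_C$. The scheme $C$ consists of the triples $(W',U',\varphi')$ such that $(W',U')\in Z_\bff$, $(\varphi',U')\in Z'_\bff$ and the equations (\ref{moment}) hold. By (\ref{fibre}), its fibre over $\xi$ is the reduced point $Y_{\ba,\bff}$. So the proper map $C\to R\times R^*$ is a closed immersion over a neighbourhood of $\xi$, and
$$(\gr\,{\cal H})_\xi=(p_*(\omega\otimes{\cal O}_C))_\xi.$$
Thus $(\gr\,{\cal H})_\xi$ is a non-zero cyclic module over a local ring, generated by the class of $\sigma$. In particular it is indecomposable.

The support of $\gr\,{\cal H}'$ is the singular support of $P_\ba$, which equals that of $\IC(\overline{S_\ba})$ and hence contains $\xi$. It follows that $(\gr\,{\cal H}'')_\xi=0$, and so the component of $\sigma$ in ${\cal H}'$ is non-zero. The lowest filtration step $F_{\min}{\cal H}'$ is therefore a non-zero direct summand of $\pi_*\omega$.

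If $X_\ba$ is empty, then $P_\ba$ vanishes on $R^\circ$, being a summand of ${\rm R}\pi_*\Q[\dim Z]$. Otherwise $\pi$ is surjective, so $\pi_*\omega$ is torsion-free, and $F_{\min}{\cal H}'$ is non-zero on $R^\circ$. In this case ${\cal H}'$ restricts on $R^\circ$ to a subvariation of ${\rm R}^{m_\ba}\pi_*\Q$. We let $L_\ba$ be its fibre at $M$. The fibre of $F_{\min}{\cal H}'$ is $L_\ba^{m_\ba,0}$, which is thus non-zero. Since $P_\ba$ is the intermediate extension of the local system $L_\ba$, part (i) of Theorem \ref{structure} follows. Part (ii) follows by restricting (\ref{dec}) to $R^\circ$ and inserting (\ref{mult}).\\

For part (iii), we use the identification
\begin{equation}\label{corr}
\Hom({\rm R}\pi_{\be'*}\Q,{\rm R}\pi_{\be*}\Q[l])=H^{\rm BM}_{2\dim Z_\be-l}(Z_{\be'}\times_RZ_\be).
\end{equation}
Under it, composition is convolution and the identity is the diagonal, and the map on stalks at $M\in R^\circ$ is the correspondence obtained by Gysin restriction to the fibre; see \cite[Section 8.6]{CG} and \cite{CH}. By the Bruhat decomposition, $\Gr_{\be'}(V)\times\Gr_\be(V)$ is paved by affine spaces, each contained in a $G$-orbit. Over each $G$-orbit, $Z_{\be'}\times_RZ_\be$ is a vector bundle. So this variety is paved by affine spaces too. Hence (\ref{corr}) vanishes for odd $l$, and for even $l$ the cycle class map identifies it with a Chow group \cite[Example 19.1.11]{Fulton}, compatibly with convolution and Gysin restriction.

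A non-zero equivariant map $L_\ba\to H^k(X)$ is given by a homogeneous element of $B_{\ba,\be}$. Composing the projection to $P_\ba$ with the corresponding inclusion in (\ref{dec}), we extend it to a morphism ${\rm R}\pi_{\bff*}\Q\to{\rm R}\pi_{\be*}\Q[k-m_\ba]$. So $k-m_\ba=2r$ is even, and the morphism is a cycle of dimension $\dim Z_\be-r$. Its restriction to the fibre over $M$ has dimension $\dim X-r$. This completes the proof of Theorem \ref{structure}.\\

We can now prove Theorem \ref{main}(i). The inclusion $N^cH^k(X)\subset F^c$ holds for every smooth projective variety. On the universal cover of $R^\circ$, the locus where a given rational class lies in $F^c$ is a closed analytic subset, and there are only countably many classes. Let $M$ lie outside the images of all those loci which are proper subsets. Then $H^k(X)\cap F^c$ consists of the classes which stay in $F^c$ under all parallel transports, so it is stable under monodromy. By Theorem \ref{structure} it is a sum of subrepresentations $\Gamma_*L_\ba$, where $\Gamma$ is a cycle on $X_\ba\times X$ of dimension $\dim X-r$ and $\Gamma_*$ is injective on $L_\ba$.

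The map $\Gamma_*$ shifts Hodge types by $(r,r)$, and $L_\ba^{0,m_\ba}\neq0$. So $\Gamma_*L_\ba$ has a non-zero part of type $(r,r+m_\ba)$. As it lies in $F^c$, we get $r\geq c$. But $\Gamma_*L_\ba$ is supported on the projection of $\Gamma$ to $X$, which has codimension at least $r$. Hence $\Gamma_*L_\ba\subset N^cH^k(X)$.

For Theorem \ref{main}(ii), let $M\in R^\circ$ and $h=\dim X$. The identity of ${\rm R}\pi_{\be*}\Q$ is the sum of the projectors onto the simple summands in (\ref{dec}). The projector onto a shift of $P_\ba$ factors through a shift of ${\rm R}\pi_{\bff*}\Q$. By (\ref{corr}), this decomposition of the identity is an equality in the Chow group of $Z_\be\times_RZ_\be$. Restricting it to the fibre over $M$ gives
$$[\Delta_X]=\sum_\lambda\Gamma_\lambda\circ\Gamma'_\lambda\qquad\mbox{in }\CH_h(X\times X),$$
with one term for each irreducible summand $L_\ba\subset H^{m_\ba+2r}(X)$. In such a term, $\Gamma_\lambda$ is a cycle of dimension $h-r$ on $X_\ba\times X$, and $\Gamma'_\lambda$ is a cycle of dimension $m_\ba+r$ on $X\times X_\ba$. Put $r'=h-m_\ba-r$. Then $\Gamma'_\lambda$ maps $\CH_i(X)$ to $\CH_{i-r'}(X_\ba)$, so the term acts as zero on $\CH_i(X)$ if $r'>i$. Moreover $H^{r,m_\ba+r}(X)\neq0$, and Serre duality gives
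$$H^{m_\ba+r',r'}(X)\neq0.$$
In particular $r'\geq0$.

Suppose that $H^{p,0}(X)=0$ for $p>n$. Only the terms with $r'=0$ act on $\CH_0(X)$, and for these $\dim\Gamma_\lambda=m_\ba\leq n$. So $\CH_0(X)$ is supported on the union of the projections of these $\Gamma_\lambda$, which has dimension at most $n$. Finally, suppose that $H^{p,q}(X)=0$ whenever $p\neq q$ and $q\leq i$. Then every term with $r'\leq i$ has $m_\ba=0$, so that $X_\ba$ is a finite set. A homologically trivial cycle on a finite set is zero. So every term annihilates the homologically trivial classes in $\CH_i(X)$, and these classes therefore vanish. This finishes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982), 5--171.
\bibitem{Brylinski} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.
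\bibitem{dCM} M.~A.~de Cataldo, L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 693--750.
\bibitem{CEFR} G.~Cerulli Irelli, F.~Esposito, H.~Franzen, M.~Reineke, \emph{Cell decompositions and algebraicity of cohomology for quiver Grassmannians}, Adv. Math. \textbf{379} (2021), 107544.
\bibitem{CG} N.~Chriss, V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{CH} A.~Corti, M.~Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math. J. \textbf{103} (2000), 459--522.
\bibitem{Deligne} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.
\bibitem{DWZ} H.~Derksen, J.~Weyman, A.~Zelevinsky, \emph{Quivers with potentials and their representations II: applications to cluster algebras}, J. Amer. Math. Soc. \textbf{23} (2010), 749--790.
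\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{Grothendieck} A.~Grothendieck, \emph{Hodge's general conjecture is false for trivial reasons}, Topology \textbf{8} (1969), 299--303.
\bibitem{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Laumon} G.~Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $D$-modules filtr\'es}, in: Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. \textbf{1016}, Springer, 1983, 151--237.
\bibitem{Nakajima} H.~Nakajima, \emph{Quiver varieties and cluster algebras}, Kyoto J. Math. \textbf{51} (2011), 71--126.
\bibitem{Qin} F.~Qin, \emph{Quantum cluster variables via Serre polynomials}, J. Reine Angew. Math. \textbf{668} (2012), 149--190.
\bibitem{Reineke} M.~Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory \textbf{16} (2013), 1313--1314.
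\bibitem{Saito1} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.
\bibitem{Saito2} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.
\bibitem{SchofieldSI} A.~Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. (2) \textbf{43} (1991), 385--395.
\bibitem{Schofield} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. (3) \textbf{65} (1992), no.~1, 46--64.
\bibitem{Voisin} C.~Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 449--475.
\end{thebibliography}
\end{document}
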